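# A necessary and sufficient condition for the Tracy–Widom law of sample correlation matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the $p\times p$ sample correlation matrix of $n$ observations with i.i.d. entries $\xi$ of finite variance, where $p/n\to\gamma$. We prove that its largest eigenvalue, with the classical centering and scaling, has a Tracy–Widom limit if and only if $t^3\mathbb P(|\xi|>t)\to0$ when $\gamma<1$, and if and only if $t^{8/3}\mathbb P(|\xi|>t)\to0$ when $\gamma>1$. For $\gamma<1$ the same criterion governs the smallest eigenvalue, and it holds exactly when the largest off-diagonal entry tends to zero. No symmetry or regular variation is assumed.

## 1. Introduction

Let $\mathbb E\xi=0$ and $\mathbb E\xi^2=1$. Let $x_1,\dots,x_p\in\mathbb R^n$, called the rows, have i.i.d. entries distributed as $\xi$. Put $y_i=x_i/|x_i|$. The sample correlation matrix is $R=(y_i^\top y_j)_{i,j\le p}$. The Pearson matrix $R^\circ$ is defined in the same way after subtracting from each row its sample mean. Assume $\gamma_n=p/n\to\gamma\in(0,\infty)$, and set
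$$\lambda_\pm=(1\pm\sqrt{\gamma_n})^2,\qquad \tau_\pm=n^{-2/3}\gamma_n^{-1/6}|1\pm\sqrt{\gamma_n}|^{4/3}.$$
Write $\mathrm{TW}_1$ for the GOE Tracy–Widom law. Write $(T_\beta)$ for the condition $\lim_{t\to\infty}t^\beta\,\mathbb P(|\xi|>t)=0$.

**Theorem 1.** *Let $\lambda_1\ge\dots\ge\lambda_p$ be the eigenvalues of $R$.*

*(a) If $\gamma<1$, the following are equivalent:*

- *$(T_3)$ holds;*
- *$(\lambda_1-\lambda_+)/\tau_+\Rightarrow\mathrm{TW}_1$;*
- *$(\lambda_--\lambda_p)/\tau_-\Rightarrow\mathrm{TW}_1$;*
- *$\max_{i\ne j}|R_{ij}|\to0$ in probability.*

*(b) If $\gamma>1$, then $(\lambda_1-\lambda_+)/\tau_+\Rightarrow\mathrm{TW}_1$ if and only if $(T_{8/3})$ holds.*

*(c) If $\gamma=1$, then $(T_3)$ is sufficient and $(T_{8/3})$ is necessary for this convergence.*

*(d) Under these sufficient conditions, for each fixed $k$, the vector $((\lambda_i-\lambda_+)/\tau_+)_{i\le k}$ has the same limit law as the $k$ largest rescaled GOE eigenvalues.*

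*All statements also hold for $R^\circ$.*

For example, Student data with three degrees of freedom obey the Tracy–Widom law when $\gamma>1$ but not when $\gamma<1$. We do not determine the exact criterion at $\gamma=1$.

### Previous results

Heiny, Mikosch and Yslas [10] proved Poisson convergence of the extreme *entries* of $R$, under a sixth moment when $p\asymp n$, and derived independence tests. The other classical extreme statistic is the largest eigenvalue.

For Wigner and sample covariance matrices, $(T_4)$ is necessary and sufficient for the Tracy–Widom law of the largest eigenvalue (Lee–Yin [13], Ding–Yang [6]). Bao, Lee and Xu [3] studied the smallest eigenvalue of heavy-tailed covariance matrices.

For correlation matrices, the Tracy–Widom law was proved under subexponential tails by Bao, Pan and Zhou [4] and by Pillai and Yin [18]. The recent general results [5, 17] assume concentration of quadratic forms. In our setting, a row can be close to a coordinate vector with polynomially large probability.

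With infinite fourth moment, the edge results known to us are of first order. Following Heiny and Mikosch [9], Lin, Pan, Zhao and Zhou [16] and Li, Lin, Liu, Xie and Zhao [14] found the phase transitions for the limits of the extreme eigenvalues. In particular, [14] proves $\lambda_1\to(1+\sqrt\gamma)^2$ under $(T_{2+2/k})$ with $k=\lfloor\sqrt\gamma\rfloor+2$. It also shows that outliers come from collisions of large entries in one column. Condition $(T_3)$ appears as well in the central limit theorem for linear statistics [15].

### What is new

The sufficiency statements in Theorem 1 give the fluctuations under the optimal tail conditions. Necessity for $\gamma\ge4$ is also new. In that range the Tracy–Widom law can fail without any outlier, because the edge itself moves. Thus the threshold for fluctuations stays at $8/3$, while the first-order threshold of [14] decreases to $2$. Necessity for $\gamma<4$ uses the collision mechanism of [14, 16], and we include a short proof for arbitrary tails.

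### Method

We study $M=\sum_i y_iy_i^\top$, which has the same nonzero eigenvalues as $R$. The $o(n)$ rows containing a large entry are collected into a matrix $A$, on which we condition.

We add the remaining rows one at a time, moving the spectral parameter so that the resolvent is almost a martingale (Section 3). This is a discrete version of the method of characteristics [1, 17, 19], and it needs no independence between columns. We then replace these rows by Gaussian ones (Section 4), using Green function comparison [7] row by row as in [18]. Self-normalization cancels the leading fourth-moment term in this comparison. Finally, a global law for $A$ locates the edge (Sections 5 and 6).

## 2. Notation and light rows

Let $e_1,\dots,e_n$ be the standard basis and $e_0=n^{-1/2}(1,\dots,1)^\top$. For a complex symmetric matrix $B$, write $B_{jk}=e_j^\top Be_k$ for $0\le j,k\le n$, and
$$\langle B\rangle=\tfrac1n\operatorname{Tr}B,\quad |B|_\infty=\max_{0\le j,k\le n}|B_{jk}|,\quad \psi(B)=\max_{0\le j\le n}\frac{|Be_j|}{\sqrt n},\quad \rho(B)=\frac1n\sum_{j}|B_{jj}-\langle B\rangle|.$$
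Sums over coordinates run from $1$ to $n$. For a random vector $y$, put
$$\Delta(B)=y^\top By-\langle B\rangle=D(B)+Q(B),$$
where $D(B)=\sum_jB_{jj}(y_j^2-\frac1n)$ and $Q(B)=\sum_{j\ne k}B_{jk}y_jy_k$.

"With overwhelming probability" (w.o.p.) means with probability $1-O(n^{-K})$ for every $K$. We write $X\prec Y$ if $|X|\le n^\varepsilon Y$ w.o.p. for each $\varepsilon>0$, uniformly in all indices. The variables concerned have polynomially bounded moments. Hence these bounds pass to expectations, and the exceptional events can be discarded in martingale inequalities.

The event $|x_i|^2<n/2$ has probability at most $e^{-cn}$, also for the truncated rows below. Its contribution is negligible in every estimate and is omitted. A zero row is normalized to $e_0$.

**Light and heavy rows.** Whenever we split the rows, we fix $\alpha\in(2,8/3)$ with $\mathbb E|\xi|^\alpha<\infty$, and $\nu\in(1/\alpha,1/2)$. Set
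$$L=n^\nu,\qquad q=L/\sqrt n,\qquad\text{so that}\qquad n^{-1/8}\le q\le n^{-c}.$$
A row is *heavy* if some entry exceeds $L$ in modulus, and *light* otherwise. It is heavy with probability $\pi\lesssim n^{1-\alpha\nu}$. A *light vector* has the law of $y_1$ given that $x_1$ is light. A *Gaussian vector* has law $N(0,I/n)$.

**Lemma 2.** *Let $y$ be light or Gaussian. For deterministic $a,a'\in\mathbb C^n$ and $B,B'$,*
$$a^\top y\prec q|a|_\infty+n^{-1/2}|a|,\qquad D(B)\prec q^2|B|_\infty,\qquad Q(B)\prec q^2|B|_\infty+\psi(B),\tag{2.1}$$
$$\mathbb E|a^\top y|^2\lesssim\frac{|a|^2}n,\qquad \mathbb E|a^\top y|^2|a'^\top y|^2\lesssim\frac{|a|^2}n\Big(\frac{|a'|^2}n+q^4|a'|_\infty^2\Big),\tag{2.2}$$
$$\mathbb E|D(B)|^2\lesssim q^4\rho(B)|B|_\infty+q^6|B|_\infty^2,\qquad \mathbb E|Q(B)|^2\lesssim n^{-2}\|B\|_F^2\le\psi(B)^2,\tag{2.3}$$
$$\mathbb E\Delta(B)=\beta\,(B_{00}-\langle B\rangle)\quad\text{for a real number }\beta\prec q^2/n,\tag{2.4}$$
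$$\mathbb E|a^\top y|^2|\Delta(B)|\prec n^{-1}|a|^2\big(\|\Delta(B)\|_{L^2}+\psi(B)+q^4|B|_\infty\big),\tag{2.5}$$
$$\mathbb E\Delta(B)\Delta(B')-\frac2{n^2}\sum_{j\ne k}B_{jk}B'_{jk}\prec q^4\psi(B)\psi(B')+\big(q^4\rho(B)+q^6|B|_\infty\big)|B'|_\infty.\tag{2.6}$$
*If $B,B',B''$ all satisfy $|\cdot|_\infty\lesssim1$ and $\psi(\cdot)\lesssim\Psi$, then*
$$\mathbb EQ(B)Q(B')Q(B'')-\frac8{n^3}\sum_{j,k,l\ \mathrm{distinct}}B_{jk}B'_{kl}B''_{lj}\prec q^4\Psi^2.\tag{2.7}$$

*Proof.* For Gaussian $y$ these follow from Wick's formula, hypercontractivity and $1/n\le q^6$. For light $y$, write $y=u/|u|$ with $u=x/\sqrt n$. The $u_j$ are i.i.d. with $|u_j|\le q$. Since $L^\alpha\ge n$,
$$\mathbb Eu_j=O(q/n),\qquad n\mathbb Eu_j^2=1+O(q^2),\qquad n\mathbb E|u_j|^k\lesssim q^k\quad(k\ge3).$$

*Large deviations.* Bernstein's inequality gives $|u|^2-1\prec q^2$, the bounds $\sum_j|u_j|^k\prec q^k$ for $k\ge3$, and the first two bounds in (2.1).

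For the third bound, delete the diagonal of $B$. The vector $B\,\mathbb Eu$ has entries $O(q\psi(B))$, so we may center $u$. By the decoupling inequality it suffices to bound $u^\top v$, where $v=Bu'$ and $u'$ is an independent copy of $u$. Bernstein's inequality gives $|v|_\infty\prec q|B|_\infty+\psi(B)$. Rosenthal's inequality in Hilbert space gives $|v|\prec\sqrt n\,\psi(B)$. Now apply the linear bound conditionally on $v$.

The estimates (2.2) and the second part of (2.3) follow by expanding in the independent $u_j$.

*Mixed moments.* Let $\beta_{k_1\dots k_r}=\mathbb Ey_1^{k_1}\cdots y_r^{k_r}$, where the subscripts on $y$ denote coordinates. By exchangeability, $n(n-1)\cdots(n-r+1)\beta_{k_1\dots k_r}$ is the expectation of a fixed polynomial in the power sums $P_k=\sum_jy_j^k$. We have $P_1\prec1$, $\mathbb EP_1^2-1\prec q^2$, $P_2=1$, and $P_k\prec q^k$ for $k\ge3$. Hence $\beta_{k_1\dots k_r}\prec n^{-r}$, and
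$$n^2\beta_{11}\prec q^2,\quad n^2\beta_{31}\prec q^3,\quad n^2\beta_{33}\prec q^6,\quad n^2\beta_{22}-1\prec q^4,\quad n^3\beta_{222}-1\prec q^4.$$
This gives (2.4) with $\beta=n\beta_{11}$.

Put $d_j=B_{jj}-\langle B\rangle$, and define $d'_j$ likewise. Since $|y|=1$, we have $D(B)=\sum_jd_jy_j^2$. As $\sum_jd_j=0$,
$$\mathbb ED(B)D(B')=(\beta_4-\beta_{22})\sum_jd_jd_j',\qquad \mathbb ED(B)Q(B')=2(\beta_{31}-\beta_{211})\sum_{j\ne k}d_jB'_{jk}.\tag{2.8}$$
Since $0\le\beta_4-\beta_{22}\lesssim q^4/n$, the first expression is $O(q^4\rho(B)|B'|_\infty)$. This completes (2.3).

Next, $\sum_kB_{jk}=\sqrt nB_{j0}$. Therefore
$$\Big|\frac1n\sum_kB_{jk}\Big|\lesssim n^{-1/2}|B|_\infty,\tag{2.9}$$
even if boundedly many terms are omitted. So the second expression in (2.8) is $\prec q^3n^{-1/2}|B|_\infty|B'|_\infty\le q^6|B|_\infty|B'|_\infty$.

In $\mathbb EQ(B)Q(B')$, the terms with two distinct indices give $2\beta_{22}\sum_{j\ne k}B_{jk}B'_{jk}$. The terms with three or four distinct indices contribute $\prec n^{-1}|B|_\infty|B'|_\infty$. Indeed, dropping the distinctness constraints costs this much, and then (2.9) applies twice. This proves (2.6).

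For (2.7), classify the index patterns by loopless multigraphs with three edges. If there is a vertex of degree one, sum over it using (2.9) and apply Cauchy–Schwarz to the other two edges. The contribution is $\prec n^{-1/2}\Psi^2\le q^4\Psi^2$. The only other graphs are the triple edge, which contributes $\prec q^6\Psi^2$, and the triangle, which gives the main term with error $\prec q^4\Psi^2$.

*Proof of (2.5).* By (2.3), $|a^\top y|^2-\sum_j|a_j|^2y_j^2$ has $L^2$ norm $O(|a|^2/n)$. So it suffices to bound $\mathbb Eu_j^2|u^\top\mathring Bu|$, where $\mathring B=B-\langle B\rangle I$. Let $u'$ be $u$ with its $j$th coordinate resampled. Then
$$|u^\top\mathring Bu|\le|u'^\top\mathring Bu'|+2|B|_\infty(u_j^2+u_j'^2)+2(|u_j|+|u'_j|)\Big|\sum_{k\ne j}B_{jk}u_k\Big|.$$
Multiply by $u_j^2$ and use independence. The expectation is $\lesssim n^{-1}(\|\Delta(B)\|_{L^2}+q^4|B|_\infty+\psi(B))$. ∎

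## 3. A local law by adding rows

Fix a sign $\pm$, where $-$ is allowed only if $\gamma<1$. Put $w_0=1\pm\sqrt\gamma$. Call a sequence of deterministic $n\times n$ matrices $A\ge0$ *admissible* if, for some small fixed $r>0$:

1. $\operatorname{rank}A=o(n)$ and $A_{00}\to0$.
2. In the $+$ case, $\|A\|\le w_0-2r$. In the $-$ case, the nonzero eigenvalues of $A$ tend uniformly to $1$.
3. $\rho((A-w)^{-1})\lesssim q^2$ uniformly for complex $|w-w_0|\le r$.

Let $N/n\to\gamma$, and define
$$m(w)=\langle(A-w)^{-1}\rangle,\qquad z(w)=w+\frac{N/n}{1+m(w)}.$$
Uniformly near $w_0$, we have $m(w)\to-1/w$ and $z(w)\to w+\gamma w/(w-1)$. So $z$ has a real critical point $w_*\to w_0$, with $z''(w_*)\to\pm2/\sqrt\gamma$. Define the edge $E_*=z(w_*)$. It tends to $w_0^2$.

Let $\sigma_0=n^\varepsilon\max(n^{-1/3},q^3)$, where $\varepsilon>0$ is small enough that $2\sigma_0\le q^2$. For $\sigma\in[\sigma_0,2\sigma_0]$, put
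$$w=w_*+\sigma(i\pm1),\quad \Pi=(A-w)^{-1},\quad m=m(w),\quad b=\frac1{1+m},\quad z_k=w+\frac{kb}n,\quad \eta_k=\operatorname{Im}z_k.$$
Then $\operatorname{Im}m\sim\sigma/w_0^2$ and
$$z_N=E_*+i|z''(w_*)|\sigma^2+O(\sigma^3).\tag{3.1}$$
Since $\eta_k$ is affine in $k$, it decreases and satisfies $\eta_k\asymp\sigma(\sigma+(N-k)/n)$. With $\psi_k^2=\sigma/(n\eta_k)$, we get
$$\sum_{k\le N}\psi_k^2\lesssim\log n,\qquad \psi_k\lesssim n^{-3\varepsilon/2}\sigma.\tag{3.2}$$

Let $y_1,\dots,y_N$ be independent, each light or Gaussian. Put $M_k=A+\sum_{i\le k}y_iy_i^\top$ and $G_k=(M_k-z_k)^{-1}$.

**Proposition 3.** *W.o.p., for all $k\le N$,*
$$|G_k-\Pi|_\infty\le n^{\varepsilon/2}q^2,\qquad \max_{0\le j\le n}|\operatorname{Im}(G_k-\Pi)_{jj}|\le\sigma,\qquad |\langle G_k\rangle-m|\le n^{-\varepsilon}\frac{\sigma^3}{\eta_k}.\tag{3.3}$$

*Proof.* We have $G_0=\Pi$. Stop the process at the first index where (3.3) fails. It suffices to show that w.o.p. the stopped process satisfies all three bounds with a gain of a power of $n$.

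**One step.** Consider $k$ before the stopping time. Write $\psi=\psi_k$, $\eta=\eta_k$ and $y=y_{k+1}$, and let $\mathbb E$ denote expectation in $y$. Put $H=(M_k-z_{k+1})^{-1}$ and $\theta_k=\langle G_k\rangle-m$, so that $|\theta_k|\lesssim n^{-\varepsilon}\sigma$.

The Ward identity gives $|G_ke_j|^2=\operatorname{Im}(G_k)_{jj}/\eta\lesssim n\psi^2$. The same bound holds for $H$, because $1/n\ll\eta$. As $H-G_k=\frac bnG_kH$, we get $|H-G_k|_\infty\lesssim\psi^2$. Using $\operatorname{Im}H\ge0$, we obtain
$$|H|_\infty\lesssim1,\qquad|\operatorname{Im}H|_\infty\lesssim\sigma,\qquad\psi(H)\lesssim\psi,\qquad\rho(H)\lesssim n^{\varepsilon/2}q^2.\tag{3.4}$$
For $\Delta=\Delta(H)$, Lemma 2 gives
$$\Delta\prec q^2,\qquad \mathbb E|\Delta|^2\lesssim\psi^2+n^{\varepsilon/2}q^6\lesssim n^{-3\varepsilon/2}\sigma^2.\tag{3.5}$$
In particular $|1+y^\top Hy|\asymp1$ w.o.p.

Let $\ell(B)$ be either an entry $B_{jl}$ or $\langle B\rangle$. Define the symmetric matrix $K$ by $\ell(Hyy^\top H)=y^\top Ky$ for all $y$. Then $\langle K\rangle=\ell(H^2)/n=O(\psi^2)$. The Sherman–Morrison formula gives
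$$\ell(G_{k+1}-G_k)=b\langle K\rangle-Z+O(\psi^4/\sigma),\qquad Z=\frac{y^\top Ky}{1+y^\top Hy}.\tag{3.6}$$
The error term is $-b^2n^{-2}\ell(G_kH^2)$, which does not depend on $y$.

**Entries.** Here $y^\top Ky=(a^\top y)(a'^\top y)$, with $a=He_j$ and $a'=He_l$. Replacing $(1+y^\top Hy)^{-1}$ by $b$ changes $Z$ by $O(|y^\top Ky|(|\theta_k|+\psi^2+|\Delta|))$ w.o.p. By (2.2), (2.4), (2.5) and (3.5), the mean of (3.6) is therefore
$$-b\beta H_{0j}H_{0l}+O_\prec(n^{-3\varepsilon/4}\sigma\psi^2).$$
These means sum over $k$ to $O_\prec(q^2)$. Since $\operatorname{Im}(bH_{0j}H_{0l})=O(\sigma)$, their imaginary parts sum to $O_\prec((q^2+n^{-3\varepsilon/4})\sigma)$.

By (2.1) and (2.2), $Z\prec q^2$ and $\mathbb E|Z|^2\prec q^4\psi^2$. Freedman's inequality bounds the martingale part by $O_\prec(q^2)$. This improves the first bound in (3.3).

Now take $j=l$. Since $y^\top(\operatorname{Im}H)y\prec\sigma$,
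$$\operatorname{Im}Z\prec|a^\top y|\,|(\operatorname{Im}a)^\top y|+\sigma|a^\top y|^2.$$
As $|\operatorname{Im}a|_\infty\lesssim\sigma$, we get $\operatorname{Im}Z\prec q\sigma$ and $\mathbb E(\operatorname{Im}Z)^2\prec\psi^2(\psi^2+q^4\sigma^2)$. By Freedman's inequality and (3.2), the imaginary part of the martingale is $\prec(q+n^{-3\varepsilon/2})\sigma$. This improves the second bound.

**Trace.** Now $K=H^2/n$, so $|K|_\infty\lesssim\psi^2$ and $\psi(K)\lesssim\psi/(n\eta)=\psi^3/\sigma$. Thus $\Delta(K)\prec\psi^2(q^2+\psi/\sigma)$. With $\tilde b=(1+\langle H\rangle)^{-1}$,
$$Z=(\langle K\rangle+\Delta(K))(\tilde b-\tilde b^2\Delta)+O_\prec(\psi^2|\Delta|^2).$$
Also $b-\tilde b=b\tilde b(\theta_k+O(\psi^2))$. Apply (2.4), (3.5), and (2.6) with $B=H$ and $B'=K$. This gives
$$\theta_{k+1}=(1+c_k)\theta_k+X_k,\qquad c_k=b\tilde b\langle H^2\rangle/n,$$
where
$$X_k\prec\frac{\sigma q^2+\psi_k}{n\eta_k},\qquad \mathbb EX_k\prec\frac{\psi_k^2+n^{\varepsilon/2}\sigma q^6}{n\eta_k}.$$
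Let $S_k=\sum_{j<k}X_j$, for the stopped process. Since $\eta_j$ decreases, Azuma's inequality gives
$$\eta_kS_k\prec n^{-1}+\sigma q^2n^{-1/2}+n^{\varepsilon/2}\sigma q^6\lesssim n^{-3\varepsilon/2}\sigma^3.$$
Here we used $n^{-1/2}\le q^4$.

The Ward identity and the relation $\eta_k-\eta_{k+1}=|b|^2\operatorname{Im}m/n$ give
$$|c_k|\le(1+O(n^{-\varepsilon}))\frac{\eta_k-\eta_{k+1}}{\eta_{k+1}}.$$
Hence $\prod_{j<l<k}(1+|c_l|)\lesssim\eta_j/\eta_k$ and $\sum_j|c_j|\lesssim\log n$. Solving the recursion,
$$\theta_k=S_k+\sum_{j<k}c_jS_j\prod_{j<l<k}(1+c_l)\prec n^{-3\varepsilon/2}\sigma^3/\eta_k.$$
This improves the third bound. ∎

**Corollary 4.** *In the $+$ case, $\lambda_2(M_N)\ge E_*-C\sigma_0^2$ w.o.p.*

*Proof.* Put $\eta=z''(w_*)\sigma_0^2$. The choices $\sigma=\sigma_0$ and $\sigma=2\sigma_0$ give $z_N=E_*+i\eta+o(\eta)$ and $z_N=E_*+4i\eta+o(\eta)$. By (3.3), the two values of
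$$\frac1n\sum_i|\lambda_i(M_N)-z_N|^{-2}=\frac{\operatorname{Im}\langle G_N\rangle}{\eta_N}$$
are of order $1/\sigma_0$ and have ratio $2+o(1)$. A single eigenvalue contributes $O(1/(n\sigma_0^4))=o(1/\sigma_0)$. If $\lambda_2<E_*-10\eta$, the ratio would be at most $116/101+o(1)$. ∎

## 4. Tracy–Widom fluctuations around $E_*$

We use the following known result.

**Gaussian edge theorem.** *Let $X$ be $N\times n$ with i.i.d. $N(0,1/n)$ entries, where $N\asymp n$. Let $\Sigma$ be deterministic and real symmetric, with bounded norm. Put*
$$f(v)=-\frac{N/n}{v}+\langle\Sigma(I+v\Sigma)^{-1}\rangle.$$
*Suppose that $f'(v_*)=0$, $|v_*|\asymp|f''(v_*)|\asymp1$ and $I+v_*\Sigma\ge cI$. Let $\tau=n^{-2/3}|f''(v_*)/2|^{1/3}$.*

- *If $v_*<0$, then $(\lambda_{\max}(X\Sigma X^\top)-f(v_*))/\tau\Rightarrow\mathrm{TW}_1$. If also $\Sigma\ge cI$, the top $k$ eigenvalues have the joint GOE limit.*
- *If $v_*>0$, then $(f(v_*)-\lambda_{\min}(X\Sigma X^\top))/\tau\Rightarrow\mathrm{TW}_1$.*

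The single-eigenvalue statements are due to Fan and Johnstone [8, Proposition 2.1, Theorems 2.7 and 2.9]. The edge $f(v_*)$ is an outermost one because $v^2f'(v)$ is strictly monotone between $0$ and $v_*$. For the joint statement, see Lee–Schnelli [12] and Knowles–Yin [11].

**Proposition 5.** *Let $\nu=0.38$, let $A$ be admissible, and let $y_1,\dots,y_N$ be light. In the $+$ case, $((\lambda_i(M_N)-E_*)/\tau_+)_{i\le k}$ has the joint GOE limit. In the $-$ case, $(E_*-\lambda_{N+\operatorname{rank}A}(M_N))/\tau_-\Rightarrow\mathrm{TW}_1$. Both statements also hold for the compression $M_N^\circ$ of $M_N$ to $e_0^\perp$.*

*Proof.* Throughout, $E=E_*+O(n^{-2/3})$.

**Step 1: Gaussian rows.** Put $\Sigma_E=E(E-A)^{-1}$. In the $+$ case, Sylvester's law of inertia gives
$$\lambda_i(A+X^\top X)\le E\iff\lambda_i(X\Sigma_EX^\top)\le E.$$
In the $-$ case, write $A=Y^\top Y$ with $Y$ of full row rank, so that $YY^\top>E$. A Schur complement in the Gram matrix of the rows of $Y$ and $X$ gives
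$$\lambda_{N+\operatorname{rank}A}(A+X^\top X)>E\iff\lambda_{\min}(X\Sigma_EX^\top)>E.$$

Take $\Sigma=\Sigma_E$ and substitute $v=w/E-1$, where now $w$ is a variable near $w_0$. Then $I+v\Sigma_E=(w-A)(E-A)^{-1}\ge cI$ for real $w$, and
$$f(v)-E=\frac{E(1+m(w))}{E-w}\,(z(w)-E).$$
Since $\operatorname{rank}A=o(n)$, the function $f$ converges locally to $-\gamma/v+1/(1+v)$. So it has a nondegenerate critical point with $w\to w_0$. There $v_*\to\mp\sqrt\gamma/w_0$ and $\tau/\tau_\pm\to1$.

The prefactor in the last display tends to $1$ as $w\to w_0$. Evaluating the identity at the local extrema of $f$ and of $z$ therefore gives $f(v_*)=E_*+o(n^{-2/3})$. The Gaussian edge theorem now gives the single-eigenvalue limits for $A+X^\top X$.

For the joint limit, note that $\Sigma_E$ decreases in $E$. Given $E_1,\dots,E_k$, bound every $\Sigma_{E_i}$ between $\Sigma_{\max E_i}$ and $\Sigma_{\min E_i}$. Both give the same limit.

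**Step 2: smoothing.** We have $q=n^{-0.12}$. Take
$$\varepsilon=10^{-3},\qquad\sigma=n^{-1/3+\varepsilon},\qquad\eta=n^{-2/3-2\varepsilon},\qquad l=n^{-2/3-\varepsilon/2},\qquad\Psi=n^{4\varepsilon}\sigma.$$
Allow any mixture of light and Gaussian rows. Let $G$ be the resolvent of $M_{N-1}$ or $M_N$ at $z\in\{E+i\eta,E+2i\eta\}$. For real $\lambda$ we have $|\lambda-z_N|\lesssim n^{4\varepsilon}|\lambda-z|$. So (3.3), (3.4) and the resolvent identity give, w.o.p.,
$$|G-\Pi|_\infty+\rho(G)\lesssim n^{\varepsilon/2}q^2,\qquad|\operatorname{Im}G|_\infty+\psi(G)\lesssim\Psi.\tag{4.1}$$

Define
$$\varphi(x)=\tfrac12+\tfrac1\pi\big(2\arctan x-\arctan\tfrac x2\big),\qquad S_E(M)=\sum_i\varphi\Big(\frac{\lambda_i(M)-E}\eta\Big).$$
Since $\varphi'(x)=6/(\pi(1+x^2)(4+x^2))$, the function $\varphi$ is a distribution function with tails $O(|x|^{-3})$. Moreover, w.o.p.,
$$\sum_{i:\,|\lambda_i-E|\ge l}\frac{\eta^3}{|\lambda_i-E|^3}\lesssim\Big(\frac\eta l\Big)^3\sum_i\frac{\sigma^4}{|\lambda_i-z_N|^2}\lesssim n^{-9\varepsilon/2}\,n\sigma^3\to0.$$
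Let $\mathcal N(E)$ count the eigenvalues of $M_N$ above $E$. It follows that, w.o.p.,
$$\mathcal N(E+l)-o(1)\le S_E(M_N)\le\mathcal N(E-l)+o(1).\tag{4.2}$$
As $l\ll n^{-2/3}$, it suffices to compare $\mathbb EF(S_{E_1},\dots,S_{E_k})$ for light and for Gaussian rows. Here $F$ and its derivatives up to order four are uniformly bounded.

**Step 3: replacing one row.** Order the rows so that the one being replaced, $y$, is last. Condition on $M_{N-1}$ satisfying (4.1). We have
$$\varphi\Big(\frac{\lambda-E}\eta\Big)=1+\frac{2\arg(\lambda-E-i\eta)-\arg(\lambda-E-2i\eta)}\pi.\tag{4.3}$$
By the matrix determinant lemma, adding $yy^\top$ increases $\sum_i\arg(\lambda_i-z)$ by
$$\arg(1+y^\top Gy)=\arg(1+\langle G\rangle)+\arg(1+U+iV).$$
Here $U=\Delta(\operatorname{Re}B)$, $V=\Delta(\operatorname{Im}B)$ and $B=G/(1+\langle G\rangle)$. By (4.1), $|\operatorname{Im}B|_\infty\lesssim\Psi$. Lemma 2 gives
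$$U\prec q^2,\qquad V\prec\Psi,\qquad \|U\|_{L^2}+\|V\|_{L^2}\lesssim\Psi.$$

Collect these variables over the $2k$ spectral parameters. Then $F(S_{E_1},\dots,S_{E_k})=\Phi(\mathbf U,\mathbf V)$. The function $\Phi$ depends only on $M_{N-1}$, has bounded derivatives near $0$, and satisfies $\Phi(\mathbf U,0)=\Phi(0,0)$ there.

Expand $\Phi$ to third order. Every nonconstant monomial contains a factor $V$, and the remainder is $O(|\mathbf V|(|\mathbf U|+|\mathbf V|)^3)$. We compare expectations for light and Gaussian $y$.

- In degree one, (2.4) gives a difference $\prec\Psi/n$.
- In degree two, (2.6) with $B'=\operatorname{Im}B$ gives a difference $\prec q^4\Psi^2+n^{\varepsilon/2}q^6\Psi$.
- In degree three, first replace each $\Delta$ by $Q$. One factor $V$ is $\prec\Psi$ and has diagonal part $\prec q^2\Psi$. The other two diagonal parts have $L^2$ norm $\lesssim n^{\varepsilon/4}q^3$. So the replacement costs $\prec n^{\varepsilon/4}q^3\Psi^2+q^2\Psi^3$. Then (2.7) gives a difference $\prec q^4\Psi^2$.
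- The remainder has expectation $\prec q^2\Psi^3$.

Each of these bounds is $O(n^{-1.01})$. Summing over the $N$ replacements proves the statements for $M_N$.

**Step 4: compression.** Let $G(z)=(M_N-z)^{-1}$. Then $\det(M_N^\circ-z)/\det(M_N-z)=G_{00}(z)$. By interlacing, the difference of the two sums of arguments lies in $(0,\pi)$, so it equals $\arg G_{00}(z)$. Hence (4.3) gives
$$S_E(M^\circ_N)-S_E(M_N)=-1+\frac{2\arg G_{00}(E+i\eta)-\arg G_{00}(E+2i\eta)}\pi.$$
Since $A_{00}\to0$, (4.1) gives $G_{00}\to-1/w_0<0$. Both arguments tend to $\pi$, so the difference tends to zero. By interlacing, the estimate leading to (4.2) also holds for $M_N^\circ$. ∎

## 5. The heavy rows, and sufficiency

Let $y=x/|x|$ be an unconditioned row, and let $\kappa=n\,\mathbb E(e_1^\top y)^4\ge1/n$. Then
$$n\,\mathbb P(|\xi|>\sqrt n)\lesssim\kappa\lesssim n\,\mathbb E\min(1,\xi^4/n^2).$$
Thus $\kappa\to0$ always, and $\kappa=o(n^{-1/3})$ under $(T_{8/3})$. The first identity in (2.8), together with a direct expansion of the off-diagonal part, gives
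$$\mathbb E|\Delta(B)|^2\lesssim\frac\kappa n\sum_j|B_{jj}-\langle B\rangle|^2+\frac1{n^2}\sum_{j\ne k}|B_{jk}|^2.\tag{5.1}$$
This and Rosenthal's inequality give, respectively,
$$\mathbb E|a^\top y|^4\lesssim\frac\kappa n|a|^4,\qquad \mathbb E|a^\top y|^s\lesssim n^{-s/2}|a|^s\quad\text{if }s\ge2\text{ and }\mathbb E|\xi|^s<\infty.\tag{5.2}$$

Let $s_\omega$ be the Stieltjes transform solving $\zeta=-1/s+\omega/(1+s)$. Its measure is the Marchenko–Pastur law $\mu_\omega$, which is supported in $\{0\}\cup[(1-\sqrt\omega)^2,(1+\sqrt\omega)^2]$.

**Lemma 6.** *Let $y_1,\dots,y_h$ be independent normalized rows, each conditioned on the same permutation-invariant event of probability $\pi$. Assume $h\le K\pi n$ with $K$ fixed. Put*
$$A=\sum_iy_iy_i^\top,\qquad\omega=h/n,\qquad G=(A-\zeta)^{-1},\qquad\delta_n=\kappa^2+1/n.$$
*For bounded $\zeta\in\mathbb C^+$, with implied constants at most $C(\operatorname{Im}\zeta)^{-C}$,*
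$$\operatorname{Var}G_{11}\lesssim\kappa,\qquad\operatorname{Var}\langle G\rangle\lesssim\delta_n/n,\qquad|\mathbb E\langle G\rangle-s_\omega|\lesssim\delta_n.$$
*If $\mathbb E|\xi|^\alpha<\infty$ with $2<\alpha<4$, then also $\mathbb E\rho(G)\lesssim n^{2/\alpha-1}$.*

*Proof.* For $g\ge0$ we have $h\,\mathbb Eg(y_1)\le Kn\,\mathbb Eg(y)$. This lets us apply (5.1) and (5.2).

A superscript $(i)$ denotes removal of row $i$. Since $A^{(i)}\ge0$, both $1+y_i^\top G^{(i)}y_i$ and $1+\langle G^{(i)}\rangle$ lie in the convex set $\{v\in\mathbb C^+:\operatorname{Im}(\zeta v)\ge\operatorname{Im}\zeta\}$. On this set $1/|v|\lesssim1$.

In particular, $|G_{11}-G^{(i)}_{11}|\lesssim|e_1^\top G^{(i)}y_i|^2$. Burkholder's inequality gives, for $1<r\le2$,
$$\mathbb E|G_{11}-\mathbb EG_{11}|^r\lesssim h\,\mathbb E|e_1^\top G^{(1)}y_1|^{2r}.$$
Take $r=2$ and $r=\alpha/2$, and use (5.2). Since the $G_{jj}$ with $j\ge1$ are identically distributed, the first and last claims follow. They also hold for $G^{(1)}$.

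Put $s'=\langle G^{(1)}\rangle$ and $\Delta=y_1^\top G^{(1)}y_1-s'$. By (5.1) and the first claim, $\omega\,\mathbb E|\Delta|^2\lesssim\delta_n$. Moreover,
$$\log\det(A-\zeta)=\log\det(A^{(1)}-\zeta)+\log(1+s')+O(|\Delta|).$$
The Efron–Stein inequality gives $\operatorname{Var}\log\det(A-\zeta)\lesssim n\delta_n$. Cauchy's formula for the derivative gives the second claim.

Let $s=\mathbb E\langle G\rangle$, so that $\mathbb E|s'-s|\lesssim\sqrt{\delta_n/n}$. Taking the expected trace of $AG=I+\zeta G$ gives
$$1+\zeta s=\omega-\omega\,\mathbb E\frac1{1+s'+\Delta}.$$
Expand the fraction in $\Delta$. By exchangeability, as in (2.4), the linear term is $\lesssim hn^{-2}(1+n\,\mathbb E(e_0^\top y_1)^2)\lesssim1/n$. Multiplying by $1+s$ and factoring the resulting quadratic, we obtain
$$(s-s_\omega)\Big(\zeta s-\frac1{s_\omega}\Big)=-(1+s)\Upsilon+O\Big(\sqrt{\frac{\delta_n}n}\Big),\qquad\Upsilon=\omega\,\mathbb E\frac{\Delta^2}{(1+s')^2(1+s'+\Delta)}.\tag{5.3}$$
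Here $|\Upsilon|\lesssim\delta_n$ and $\operatorname{Im}(\zeta s-1/s_\omega)\ge\operatorname{Im}\zeta$. This proves the third claim. ∎

For $g\in C_c^\infty(\mathbb R)$, the Helffer–Sjöstrand formula expresses $g(A)$ as an integral of resolvents against a compactly supported weight. The weight can be chosen to vanish on $\mathbb R$ to any prescribed order. Hence, for any family of such $g$ with a common compact support and uniformly bounded derivatives,
$$\mathbb E\sup_g\Big|\langle g(A)\rangle-\int g\,d\mu_\omega\Big|\lesssim\delta_n,\qquad\mathbb E\sup_g\rho(g(A))\lesssim n^{2/\alpha-1}=o(q^2).\tag{5.4}$$

From now on, $A$ is the sum of $y_iy_i^\top$ over the $h$ heavy rows, $\Gamma$ is their Gram matrix, and $N=p-h$. Since $\mathbb P(h>K\pi n)\lesssim1/K$, we may apply (5.4) conditionally on $h$ to get bounds in probability. For $h\le K\pi n$, Hölder's inequality and (5.2) also give
$$\sup_{|v|=1}\mathbb E[v^\top Av\mid h]\lesssim\pi^{1-2/\alpha}\to0.\tag{5.5}$$

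**Lemma 7.** *Under $(T_3)$, $\|\Gamma-I\|\to0$ in probability. Under $(T_{8/3})$, $\|\Gamma\|\le2+o_{\mathbb P}(1)$.*

*Proof.* We use resampling, as in [2]. Form the bipartite graph of positions with $|x_{ij}|>L$. With probability tending to one, it has bounded degrees and at most $n^{1-c}$ edges.

Replace the entries at these positions by independent copies of $\xi$ conditioned on $|\xi|\le L$. The resulting matrix $\tilde x$ has i.i.d. entries and is independent of the graph. On the heavy rows, put $S=\tilde x/\sqrt n$ and $B=(x-\tilde x)/\sqrt n$.

Let $\mathcal C$ be the set of columns that meet an edge. The columns of $S$ are independent and have squared norms $\prec q^2+h/n$. Apply the matrix Bernstein inequality to the columns of $S$, and to the entries of the submatrix $S_{\mathcal C}$. It gives $\|SS^\top-I\|\to0$ and $\|S_{\mathcal C}\|\to0$ in probability.

Let $\Lambda=\operatorname{diag}(|x_i|/\sqrt n)\ge1/2$ and $V=\Lambda^{-1}B$. The matrix $V$ is supported on the edges, where its entries are $y_{ij}+O(q)$. So $\|V\|\lesssim1$, and
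$$\Gamma=\Lambda^{-1}(S+B)(S+B)^\top\Lambda^{-1}=\Lambda^{-2}+VV^\top+o_{\mathbb P}(1)$$
in norm. Thus $\Gamma-I$ equals the off-diagonal part of $VV^\top$, up to $o_{\mathbb P}(1)$.

Fix $\delta>0$ and delete the edges with $|x_{ij}|\le\delta\sqrt n$. This changes $V$ by $O(\delta+q)$ in norm.

Under $(T_3)$, the expected number of remaining pairs of edges in a common column is $\lesssim n^3\mathbb P(|\xi|>\delta\sqrt n)^2\to0$. If there is no such pair, the off-diagonal part vanishes.

Under $(T_{8/3})$, the expected number of remaining connected triples of edges is $\lesssim n^4\mathbb P(|\xi|>\delta\sqrt n)^3\to0$. If there is no such triple, the off-diagonal part consists of disjoint $2\times2$ blocks of norm at most $1+O(q)$.

Letting $\delta\to0$ proves both claims. ∎

**Proof of sufficiency in Theorem 1.** Assume $(T_3)$, or assume $(T_{8/3})$ and $\gamma>1$. Take $\alpha=2.65$ and $\nu=0.38$.

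By Lemma 7, the spectrum of $A$ approaches $\{0,1\}$ in the first case and $[0,2]$ in the second. In either case this set avoids $w_0$. Apply (5.4) to the functions $(x-w)^{-1}$, for $w$ near $w_0$, multiplied by a smooth cutoff around this set.

Together with (5.5), this shows that $A$ satisfies the admissibility conditions in probability. It also gives
$$\sup_{|w-w_0|\le r}|m(w)-s_\omega(w)|=O_{\mathbb P}(\delta_n)=o_{\mathbb P}(n^{-2/3}).$$
If $m$ is replaced by $s_\omega$, the function $z(w)$ becomes
$$w+\frac{N/n}{1+s_\omega(w)}=-\frac1{s_\omega(w)}+\frac{\gamma_n}{1+s_\omega(w)}.\tag{5.6}$$
The local extremum of (5.6) near $w_0$ is exactly $\lambda_\pm$. Hence $E_*=\lambda_\pm+o_{\mathbb P}(n^{-2/3})$.

Every subsequence has a further subsequence along which these statements hold almost surely. Given the heavy rows, the others are independent light vectors. Proposition 5 therefore gives all the asserted limit laws for $R$.

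For $R^\circ$, note that $\sum_jy_{ij}\prec1$. Indeed, the entries below $L$ are handled by Bernstein's inequality, and the number of other entries is $\prec1$. Let $J=I-e_0e_0^\top$. Then $|Jy_i|^2=1+O_\prec(1/n)$, and $R^\circ$ is the Gram matrix of the vectors $Jy_i/|Jy_i|$. So the nonzero eigenvalues of $R^\circ$ and $M^\circ$ agree up to factors $1+O_\prec(1/n)$, and Proposition 5 applies again.

Finally, assume $(T_3)$. The entries $R_{ij}$ between distinct heavy rows tend uniformly to zero by Lemma 7. All other off-diagonal entries are $\prec q$ by (2.1). Also $R^\circ_{ij}-R_{ij}\prec1/n$. ∎

## 6. Necessity

We will use that $\lambda_1(R^\circ)\ge\lambda_1(JMJ)\ge\lambda_2(M)$.

### 6.1 Collisions

**Lemma 8.** *Suppose that $(T_{2+2/k})$ fails for an integer $k\ge2$.*

*(i) If $k=2$, then for every $\delta>0$, along a subsequence, $\max_{i\ne j}|R_{ij}|\ge1-\delta$ and $\lambda_p\le\delta$ with probability bounded below.*

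*(ii) If $k>1+\sqrt\gamma$, then for some $c>0$, along a subsequence, $\lambda_1\ge\lambda_++c$ with probability bounded below.*

*The same holds for $R^\circ$.*

*Proof.* Fix a small $\delta>0$. Say that a row *hits* $j$ if $y_i$ is within distance $\delta$ of $\pm e_j$. This has probability $r\ge\frac12\mathbb P(|\xi|>C_\delta\sqrt n)$. A row hits at most one $j$, so $nr\le1$.

Let $W$ count the indices hit by at least $k$ of the first $\lfloor\delta p\rfloor$ rows. Then $\mathbb EW\gtrsim n(nr)^k$, which by assumption does not tend to zero. Multinomial counts are negatively associated, so $\mathbb EW^2\le\mathbb EW+(\mathbb EW)^2$. Thus $\mathbb P(W\ge1)$ is bounded below along a subsequence. Considering a $2\times2$ principal minor proves (i).

For (ii), let $M'$ be the sum of $y_iy_i^\top$ over the other rows. It is independent of the collision, and its law is permutation-invariant. So we may take the collision index to be $1$. Then $M\ge M'+ke_1e_1^\top-O(\delta)$.

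Apply Lemma 6 with $\pi=1$. It gives $(M'-\zeta)^{-1}_{11}\to s_{\gamma'}(\zeta)$ in probability, where $\gamma'=(1-\delta)\gamma$. Hence the spectral measure of $M'+ke_1e_1^\top$ at $e_1$ converges to the measure with Stieltjes transform $s_{\gamma'}/(1+ks_{\gamma'})$.

Since $k>1+\sqrt{\gamma'}$, that measure has an atom at $k+\gamma'k/(k-1)$. As $k+\gamma k/(k-1)>(1+\sqrt\gamma)^2$, a small enough $\delta$ proves (ii).

For $R^\circ$, use $JM'J$ and $Je_1=e_1+o(1)$. The resolvents of $JM'J$ and $M'$ differ by a bounded matrix of rank at most two. By permutation invariance, their $(1,1)$ entries differ by $O(1/n)$ in $L^1$. ∎

The cases $k=2$ and $k=3$ prove all the necessity statements for $\gamma<4$.

### 6.2 Displacement of the edge

Let $\gamma\ge4$. Suppose, for a contradiction, that the Tracy–Widom limit holds and $(T_{8/3})$ fails.

Put $\alpha_0=\sup\{\alpha:\mathbb E|\xi|^\alpha<\infty\}$, so that $\alpha_0\le8/3$. Lemma 8(ii) forces $\alpha_0>2$. Since $\kappa\gtrsim n\mathbb P(|\xi|>\sqrt n)$, we can pass to a subsequence on which
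$$\kappa\gtrsim n^{-1/3},\qquad\kappa\ge n^{1-\alpha_0/2-o(1)}.$$
If $\alpha_0=8/3$, take $\nu=0.38$. Otherwise take $\nu$ slightly above $1/\alpha_0$. In both cases choose $\alpha\in(1/\nu,\alpha_0)$. Since $\alpha_0<3$, these choices ensure $q^3\le n^{-c}\kappa$.

Choose $g_0\in C_c^\infty(\mathbb R)$ with $g_0(x)=x$ on $[-1,2.8]$, with $g_0\le2.9$ everywhere, and with $0\le g_0(x)\le x$ for $x\ge0$. Put $\hat A=g_0(A)\le A$. Since $w_0=1+\sqrt\gamma\ge3$, (5.4) and (5.5) show that $\hat A$ is admissible in probability. Let $\hat E_*$ be its edge.

**Lemma 9.** *With probability tending to one, $\hat E_*\ge\lambda_++c\kappa^2$.*

*Proof.* Light rows contribute $O(q^4)=o(\kappa)$ to $\kappa$. Hence $\pi\gtrsim\kappa$, and we may condition on $h\sim p\pi$. We use the notation of Lemma 6, and let $\beta_4,\beta_{22}$ now denote the moments of a heavy row. Then $\omega\to0$, $h\beta_4\sim\gamma\kappa$ and $\sqrt{\delta_n/n}=o(\kappa^2)$.

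**The collision variable.** Put
$$d_j=A^{(1)}_{jj}-\frac{h-1}n,\qquad Z=\sum_jy_{1j}^2d_j\ge-\omega.$$
By (2.8),
$$\omega\,\mathbb EZ^2=h(h-1)(\beta_4-\beta_{22})(\beta_4-n^{-2})\sim\gamma^2\kappa^2.\tag{6.1}$$
Each $d_j$ is a sum of independent centered variables bounded by $1$, with total variance $O(\kappa)$. Bennett's inequality gives $\mathbb P(d_j>x)\le(C\kappa/x)^x$, so $\mathbb E(d_j-2)_+^2\lesssim\kappa^2$. On $\{Z>3\}$ we have $Z\le3\sum_jy_{1j}^2(d_j-2)_+$. Therefore
$$\omega\,\mathbb EZ^2\mathbf 1_{Z>3}\lesssim(\kappa+\omega)\kappa^2=o(\kappa^2).\tag{6.2}$$

**Linearizing $\Delta$.** Fix $\zeta\in\mathbb C^+$, and put
$$s_0=-\frac1\zeta,\qquad\chi=\frac{s_0^2}{1+s_0}=\frac1{\zeta(\zeta-1)},\qquad \mathcal E=G^{(1)}-s_0I.$$
The spectral theorem gives $|\mathcal Ev|^2\lesssim v^\top A^{(1)}v$. By (5.5), $\mathbb E|\mathcal Ev|^2\to0$ uniformly over deterministic real unit vectors $v$.

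Let $a=\mathcal Ee_1$. By the Sherman–Morrison formula, removing the first row changes $G_{11}+\chi A_{11}$ by at most
$$C\big(|y_{11}||a^\top y_1|+|a^\top y_1|^2+y_{11}^2|\mathcal Ey_1|\big).$$
The matrix $\mathcal E$ is bounded and independent of $y_1$. By (5.2), $h$ times the second moment of this expression is $o(\kappa)$. The Efron–Stein inequality gives $\operatorname{Var}(G_{11}+\chi A_{11})=o(\kappa)$.

The same bound holds with one row removed. Applying (5.1) to $G^{(1)}+\chi\operatorname{diag}(d_j)$, we obtain
$$\omega\,\mathbb E|\Delta+\chi Z|^2=o(\kappa^2).\tag{6.3}$$

**The correction to the global law.** We have $s'=s_0+O(\omega)$. Also
$$1+s_0-\chi Z_+=\chi\big((\zeta-1)^2-Z_+\big)$$
is bounded away from zero. By (6.1)–(6.3), we may make the following changes in $\Upsilon$ at a cost of $o(\kappa^2)$: replace the numerator by $\chi^2Z^2\mathbf 1_{Z\le3}$, and replace the denominator by $(1+s_0)^2(1+s_0-\chi Z_+)$. Then (5.3) gives
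$$\mathbb E\langle G\rangle-s_\omega=-\omega\,\mathbb E\frac{Z^2\mathbf 1_{Z\le3}}{(\zeta-1)^3\big((\zeta-1)^2-Z_+\big)}+o(\kappa^2).\tag{6.4}$$

The factor $-1/((\zeta-1)^3((\zeta-1)^2-Z_+))$ is the fourth divided difference of $x\mapsto(x-\zeta)^{-1}$ at the nodes $1,1,1,1\pm\sqrt{Z_+}$. For $Z\le3$ these nodes lie in $(-1,2.8)$.

Apply the Helffer–Sjöstrand formula to $g(x)=(w-g_0(x))^{-1}-w^{-1}$, with $w$ real and near $w_0$. Lemma 6 justifies dominated convergence in (6.4) after division by $\kappa^2$. It also shows that the fluctuations are $o_{\mathbb P}(\kappa^2)$. Uniformly in $w$, we get
$$s_\omega(w)-\langle(\hat A-w)^{-1}\rangle=\omega\,\mathbb E\frac{Z^2\mathbf 1_{Z\le3}}{(w-1)^3\big((w-1)^2-Z_+\big)}+o_{\mathbb P}(\kappa^2).$$
By (6.1) and (6.2), the main term is at least $c\kappa^2$. So, with probability tending to one, the function $z(w)$ for $\hat A$ exceeds (5.6) by at least $c'\kappa^2$ near $w_0$. Taking local minima proves the lemma. ∎

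**End of the proof of Theorem 1.** Let $\hat M\le M$ be obtained from $M$ by replacing $A$ with $\hat A$.

If $\alpha_0=8/3$, Lemma 9 gives $\hat E_*\ge\lambda_++c\tau_+$. Apply Proposition 5 to $\hat M$ and $\hat M^\circ$. For both $R$ and $R^\circ$, along our subsequence,
$$\limsup\mathbb P(\lambda_1\le\lambda_+)\le\mathrm{TW}_1((-\infty,-c])<\mathrm{TW}_1((-\infty,0]).$$

If $\alpha_0<8/3$, then $\kappa\ge n^{-1/3+c}$, and we can choose $\varepsilon$ so that $\sigma_0=o(\kappa)$. By Corollary 4 and Lemma 9, with probability tending to one,
$$\min(\lambda_1(R),\lambda_1(R^\circ))\ge\lambda_2(\hat M)\ge\lambda_++c\kappa^2.$$
Here $\kappa^2/\tau_+\to\infty$.

Both cases contradict the Tracy–Widom limit. ∎
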